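\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\sys}{\mathrm{sys}}
\def\e{\varepsilon}

\begin{document}

\title[Systole of spherical space forms]{Systole of spherical space forms with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chow and Wan recently asked for the sharp constant in the inequality between scalar curvature and systole on lens spaces. We determine the optimal power with which this constant decays in the order of the fundamental group. Every metric on $\mathbb S^3/\Gamma$ with scalar curvature at least $6$ has systole at most $|\Gamma|^{-\sqrt3/2+o(1)}$, and the exponent $\sqrt3/2$ cannot be increased.
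\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in Riemannian geometry is that a positive lower bound on scalar curvature forces a manifold to be small in some directions. In dimension three, it follows from the work of Gromov and Lawson \cite{GL} that a non-simply connected spherical space form with $\scal\geq 6$ contains a non-contractible loop of universally bounded length. The least length of such a loop is called the systole and is denoted by $\sys(g)$. On $\mathbb{RP}^3$, Bray, Brendle, Eichmair and Neves \cite{BBEN} obtained the sharp bound $\sys(g)\leq\pi$ by using area-minimizing projective planes. As noted by Richard \cite[Remark 4.2]{Richard}, a difficulty with other lens spaces is that a short loop on a minimal torus may be contractible in the ambient manifold.

Recently, Chow and Wan \cite{CW} used Ricci flow with surgery to prove that $\sys(g)<\pi$ on $\mathbb S^3/\Gamma$ whenever $|\Gamma|>2$. It is convenient to discuss such results in terms of the following invariant.

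\begin{defn}
Suppose $Y=\mathbb S^3/\Gamma$ is a spherical space form with $\Gamma\neq1$. Its scalar-systolic constant is
\begin{equation}
\mathcal S(Y)=\sup_g\Big(\min_Y\scal(g)\cdot\sys(g)^2\Big),
\end{equation}
where $g$ ranges over all Riemannian metrics on $Y$.
\end{defn}

Thus $\mathcal S(Y)\leq6\pi^2$, which is the best general bound we know of in the literature. In \cite[Remark 1.6]{CW}, Chow and Wan posed the problem of finding $\mathcal S(Y)$ for lens spaces, and suggested the value $32\pi^2/p^2$ for $L(p,1)$. See He and Li \cite{HL} for the analogous problem for the $\pi_2$-systole. Round metrics have systole of order $|\Gamma|^{-1}$, and one would like to know how much of this decay survives when only the scalar curvature is controlled. Our main result answers this question.

\begin{thm}\label{main}
For every $\beta<\sqrt3/2$, there is a constant $C(\beta)$ such that the following holds. If $Y=\mathbb S^3/\Gamma$ is a spherical space form with $\Gamma\neq1$ and $g$ is a metric on $Y$ with $\scal(g)\geq6$, then
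\begin{equation}
\sys(g)\leq C(\beta)\,|\Gamma|^{-\beta}.
\end{equation}
\end{thm}

No symmetry or further curvature bound is assumed. An explicit construction shows that the exponent is optimal.

\begin{prop}\label{example}
There are $c>0$ and lens spaces with fundamental groups of arbitrarily large order $p$ which carry metrics with $\scal\geq6$ and $\sys\geq c\,p^{-\sqrt3/2}$.
\end{prop}

Together, these give the rate of decay of the scalar-systolic constant.

\begin{cor}\label{rate}
As $Y=\mathbb S^3/\Gamma$ ranges over all spherical space forms, or over all lens spaces,
\begin{equation}
\limsup_{|\Gamma|\to\infty}\frac{\log\mathcal S(Y)}{\log|\Gamma|}=-\sqrt3.
\end{equation}
\end{cor}

We do not compute $\mathcal S(Y)$ for any individual $Y$. We expect that Theorem~\ref{main} also holds for $\beta=\sqrt3/2$, but our argument does not give this.

The proof of Theorem~\ref{main} uses foliations by tori of constant mean curvature. Locally these are constructed as in the splitting theorems of Cai and Galloway \cite{CG}, Bray, Brendle and Neves \cite{BBN}, and Zhu \cite{Zhu}. Along such a foliation, the conformal structure of the leaves can change only if the mean curvature grows at a definite rate, and this rate accounts for the exponent. An arbitrary metric is too rough to carry the foliation, so we construct it in time slices of the Ricci flow. A mod $2$ degree argument, starting from the Clifford torus near the extinction time, produces a first leaf. We then follow the foliation, and pass to an earlier time whenever the leaves become too small.

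The paper is arranged as follows. Section 2 recalls what we need about Ricci flow with surgery and derives two consequences. Section 3 studies the foliation and finds the first leaf. The results stated above are proved in Section 4.

\section{Results of Perelman, Bamler and Chow-Wan}

In this section and the next, $Y$ is an oriented lens space whose fundamental group $\Gamma$ has order $p\geq3$, and $g$ is a metric on $Y$ with $\scal\geq6$. The letters $C$ and $c$ denote positive universal constants which may change from line to line.

Let $g(t)$ be Perelman's Ricci flow with $\delta$-cutoff starting from $g$, see \cite{Perelman,KL}. It is constructed for a normalized multiple of $g$ and then scaled back. We may take $\delta$ as small as we like. A surgery only affects points whose scalar curvature exceeds a threshold which tends to infinity as $\delta\to0$.

\begin{lma}[Section 3 of \cite{CW}]\label{lma:CW}
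Suppose $\delta$ is small. Until it is discarded, exactly one component $Y_t$ of the time $t$ slice is diffeomorphic to $Y$, and a surgery on it replaces balls by balls. While $Y_t$ exists, we have $t\leq1/4$, $\scal(g(t))\geq6$ and
\begin{equation}\label{sys-monotone}
\sys(g)^2\leq\sys(Y_t,g(t))^2+4\pi^2t.
\end{equation}
\end{lma}

Let $\tilde Y_t$ be the universal cover of $Y_t$. We say that $x\in\tilde Y_t$ is \emph{$r$-regular} if $|\Rm|\leq r^{-2}$ on $B_t(x,r)$ and the injectivity radius at $x$ is at least $10^{-3}r$.

\begin{lma}[Sections 6.3 and 6.8 of \cite{Perelman}, Section 3 of \cite{Bamler}]\label{lma:Perelman}
There are universal constants $\bar r,\tau\in(0,1)$ and $C$ such that the following holds for any $r_0>0$, provided $\delta$ is small depending on $g$ and $r_0$. If $r_0\leq r\leq\bar r\sqrt t$ and $x\in\tilde Y_t$ is $r$-regular, then $B_t(x,1000r)\times[t-\tau r^2,t]$ is unaffected by surgery and $|\Rm|\leq Cr^{-2}$ there.
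\end{lma}

Here Perelman's estimates are applied to the lifted flow, as in \cite{Bamler}. His 6.8 gives a small parabolic neighborhood and 6.3 bounds the curvature on a large ball. Applying 6.8 again at the points of that ball gives the form stated above.

We also need to know that $Y_t$ becomes round long before it reaches the surgery scale.

\begin{lma}\label{lma:terminal}
Let $\mathcal U$ be a $C^\infty$ neighborhood of the set of round metrics on $Y$, invariant under scaling and diffeomorphisms. There is $r_0>0$ such that for arbitrarily small $\delta$, we can find a time $T$ with the following properties:
\begin{enumerate}
\item[(i)] $(Y_T,g(T))$ belongs to $\mathcal U$ and has diameter less than $\bar r\sqrt T$;
\item[(ii)] if $t\leq T$, $x\in Y_t$, $\scal(x,t)\leq r^{-2}$, and $\Gamma$ is generated by loops at $x$ of length at most $r$, then $r\geq r_0$.
\end{enumerate}
\end{lma}

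\begin{proof}
Fix a large $R_*$, independent of $\delta$, such that all points with $\scal\geq R_*$ have canonical neighborhoods \cite[Sections 69 and 77]{KL}. A closed orientable manifold covered by necks and caps is $\mathbb S^3$, $\mathbb{RP}^3$, $\mathbb{RP}^3\#\mathbb{RP}^3$ or $\mathbb S^2\times\mathbb S^1$. Hence $Y_t$ is almost round as soon as $\min_{Y_t}\scal\geq R_*$. This happens before $Y_t$ is discarded. It cannot be caused by a surgery, since a surgery leaves a cap. So there is a first time $t_1$ with $\min_{Y_{t_1}}\scal=R_*$, and $t_1$ has a positive lower bound independent of $\delta$.

Along a sequence $\delta\to0$, the manifolds $(Y_{t_1},g(t_1))$ converge smoothly to a positively curved limit. By Hamilton's theorem \cite{Hamilton} and continuous dependence on the initial metric, (i) holds at some $T\geq t_1$ such that the curvature on $[t_1,T]$ is bounded independently of $\delta$. For small $\delta$, no surgery occurs on $Y_t$ in this interval.

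In (ii), the canonical neighborhood of $x$ cannot be a neck or a cap. Indeed, it would contain $B_t(x,r)$ and have fundamental group of order at most $2$. Thus $\scal(x,t)$ is bounded independently of $\delta$. Perelman's gradient and non-collapsing estimates then bound the injectivity radius at $x$ from below, independently of $\delta$. This gives (ii).
\end{proof}

Since $\scal\geq0$, small scalar curvature at a regular point controls the full curvature tensor.

\begin{prop}\label{prop:flat}
For $\omega>0$ and $\Lambda\geq2$, there is $\omega_1>0$ depending only on $\omega$ and $\Lambda$ such that the following is true. Let $x\in\tilde Y_t$ satisfy $\scal(x,t)\leq\omega_1r^{-2}$.
\begin{enumerate}
\item[(i)] If $r_0\leq r\leq\bar r\sqrt t$ and $x$ is $r$-regular, then on $B_t(x,100r)\times[t-\tau r^2/2,t]$,
\begin{equation}\label{small-Rm}
|\nabla^j\Rm|\leq\omega r^{-2-j}\quad\text{for }0\leq j\leq1/\omega.
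\end{equation}
\item[(ii)] If $r=\bar r\sqrt t\geq\Lambda r_0$ and all points of $B=B_t(x,10\sqrt t)$ are $r$-regular, then $B\times[t/\Lambda^2,t]$ is unaffected by surgery and \eqref{small-Rm} holds there. Moreover, all points of $B$ are $(r/\Lambda)$-regular at time $t/\Lambda^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a sequence of such points with $\omega_1\to0$, rescaled so that $r=1$. By Lemma~\ref{lma:Perelman} and Shi's estimates, the flows subconverge smoothly on balls of radius $200$ and a time interval $(-\tau,0]$. The limit has $\scal\geq0$, with equality at the base point at time $0$. Since $(\partial_t-\Delta)\scal=2|\Ric|^2$, the strong maximum principle shows that the limit is Ricci flat, and hence flat and static. This proves (i).

For (ii), applying (i) along chains of at most $1/\bar r$ balls shows that the curvature tends to zero uniformly on $B$. Fix times $t=t_0>\dots>t_n=t/\Lambda^2$ in geometric progression, with ratio at least $1-\tau\bar r^2/2$ and with $n$ depending only on $\Lambda$. Suppose $y\in B$ is $\bar r\sqrt{t_i}$-regular at time $t_i$ and $\scal(y,t_i)\to0$. The limit around $y$ is flat and static on $[t_{i+1},t_i]$, so the same two properties hold at time $t_{i+1}$. Induction on $i$ gives (ii).
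\end{proof}

Inequality \eqref{sys-monotone} loses all information about loops much shorter than $\sqrt t$. The next proposition recovers it. A related use of scalar curvature to control the distortion of the metric appears in Lee, Naber and Neumayer \cite{LNN}.

\begin{prop}\label{prop:transfer}
For $\e\in(0,1)$, there is $\omega_2=\omega_2(\e)>0$ such that the following is true. Suppose all points of $B=B_t(x,10\sqrt t)\subset\tilde Y_t$ are $\bar r\sqrt t$-regular and $t\cdot\scal(x,t)\leq\omega_2$. If some $\gamma\in\Gamma\setminus\{1\}$ moves each point of $B$ by at most $\ell$, where $10r_0/\bar r\leq\ell\leq\sqrt t$, then $\sys(g)\leq C\ell^{1-\e}$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:flat}(ii) with $\Lambda=10$ and $\omega$ small. Pull the flow back by $\exp_x$ to $\{|y|\leq4\sqrt t\}$. We may assume that $\Delta|y|^2\leq7$ there at all times $t'\in[t/100,t]$. Let $R_0$ be the minimum of $\scal(\cdot,t/100)$ on this set, attained at $x'$. By the maximum principle,
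\begin{equation*}
\scal(y,t')\geq R_0\left(1-\frac{|y|^2+7(t'-t/100)}{16t}\right).
\end{equation*}
Hence $R_0\leq2\,\scal(x,t)$. Also $B_{t/100}(x',\sqrt t)\subset B_t(x,6\sqrt t)$. It follows that the regularity and curvature assumptions hold again at $(x',t/100)$, and $\gamma$ moves the points of the new ball by at most $(1+\e)\ell$.

We repeat this until $10^{-n}\sqrt t<(1+\e)^n\ell$, which happens with $n\leq1+\log_{10}(1/\ell)$. Then \eqref{sys-monotone} at time $100^{-n}t$ gives $\sys(g)\leq C(1+\e)^n\ell\leq C\ell^{1-\e}$.
\end{proof}

\section{Foliation by tori under $\scal\geq6$}

In this section, $\e$ is a small constant and $L$ is a large constant. Let $\Sigma$ be a Heegaard torus, so that it bounds two solid tori $V_1$ and $V_2$. Their meridians $\mu_1,\mu_2$ form a basis of the kernel $\mathcal K$ of the surjection $H_1(\Sigma;\mathbb Z)\to\Gamma$.

We equip $\Sigma$ with the flat metric which is conformal to the induced metric and has the same area $A$. Let $d$ be its diameter, and let $|\xi|$ be the resulting Euclidean norm on $H_1(\Sigma;\mathbb R)$. Define
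\begin{equation}
\kappa=\min_{\xi\in\mathcal K\setminus\{0\}}|\xi|,\qquad a=\min\{|\mu_1|,|\mu_2|\},\qquad m=\min\{100\kappa,\,a/L\}.
\end{equation}
Note that $a\geq\kappa$ and $m\geq\kappa/L$. The shortest non-zero vector $\eta$ of any flat torus satisfies $|\eta|^2\leq2A/\sqrt3$ and $2d\leq|\eta|+A/|\eta|$, and hence
\begin{equation}\label{lattice}
d\,|\eta|\leq1.1A.
\end{equation}

We begin with two bounds for meridians. The second is contained in \cite{Ambrozio}, and the first adapts the argument of Choi and Wang \cite{ChoiWang}.

\begin{lma}\label{lma:meridian}
Suppose $V$ is a solid torus with $\scal\geq6$ whose boundary has constant mean curvature $H\geq0$. Then $\partial V$ contains a meridian of length at most $\min\{6,2\pi/H\}$.
\end{lma}

\begin{proof}
Let $D$ be a least area meridian disc with free boundary \cite{MY}, and let $\ell$ be the length of $\partial D$. Write $K_D$ for its Gauss curvature and $k_g$ for the geodesic curvature of $\partial D$. The stability inequality and the Gauss equation give
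\begin{equation}\label{stability}
\int_D\left(|\nabla\psi|^2+K_D\psi^2\right)+\int_{\partial D}k_g\psi^2\geq3\int_D\psi^2+H\int_{\partial D}\psi^2.
\end{equation}
Taking $\psi=1$, we get $H\ell\leq2\pi$. Next, let $u$ be the harmonic function on $D$ with boundary value $\cos(2\pi s/\ell)$, where $s$ is the arc length. By \eqref{stability} with $\psi=|\nabla u|$ and Reilly's formula,
\begin{equation*}
\begin{split}
3\int_D|\nabla u|^2&\leq\int_D\left(|\nabla^2u|^2+K_D|\nabla u|^2\right)+\int_{\partial D}k_g|\nabla u|^2\\
&=-2\int_{\partial D}u_\nu u_{ss}=\frac{8\pi^2}{\ell^2}\int_D|\nabla u|^2.
\end{split}
\end{equation*}
Thus $\ell^2\leq8\pi^2/3<36$.
\end{proof}

\begin{defn}
A collar at scale $r$ is an embedding of $\mathbb T\times[-10r,10r]$ in $Y_t$ such that:
\begin{enumerate}
\item[(a)] $\mathbb T$ is a flat torus of diameter less than $r$;
\item[(b)] the image of $\mathbb T\times\{0\}$ is a Heegaard torus;
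\item[(c)] after both are scaled by $r^{-2}$, the pulled back metric and the product metric differ by less than $\e$ in $C^4$.
\end{enumerate}
\end{defn}

\begin{lma}\label{lma:foliation}
There is a universal $c_0>0$ such that the following holds in any collar, rescaled so that $r=1$. For each $|s|\leq5$, there is a unique function $u_s$ on $\mathbb T$ with mean zero and $\|u_s\|_{C^{2,1/2}}\leq c_0$ such that the graph of $s+u_s$ has constant mean curvature. It depends smoothly on $s$ and on the metric, and
\begin{equation}
\|u_s\|_{C^{2,1/2}}+\|\partial_su_s\|_{C^{2,1/2}}\leq C\e.
\end{equation}
On each graph, the induced metric and the flat metric agree up to a factor $1+C\e$.
\end{lma}

\begin{proof}
The first non-zero eigenvalue of $\mathbb T$ is at least $\pi^2$. Averages over $\mathbb T$ are comparable to averages over unit discs in its universal cover. By local elliptic estimates on these discs, $\Delta:C^{2,1/2}\to C^{0,1/2}$ is invertible on functions with mean zero, with a bound independent of $\mathbb T$.

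Let $\Psi_s(u)$ be the mean curvature of the graph of $s+u$ minus its average over $\mathbb T$. Then $\Psi_s(0)$ and $\partial_s\Psi_s$ are $O(\e)$, and $D\Psi_s|_u=-\Delta+O(\e+\|u\|_{C^{2,1/2}})$. The inverse function theorem gives the assertions on $u_s$. The graphs have Gauss curvature $O(\e)$, so the same elliptic estimates bound the conformal factor.
\end{proof}

The graphs with $|s|<r$ in a collar at scale $r$ will be called \emph{leaves at scale $r$}. The next lemma is the source of the exponent in Theorem~\ref{main}.

\begin{lma}\label{lma:ODE}
Let $\Sigma_s$ be a family of tori which is locally given by Lemma~\ref{lma:foliation}. Let $h$ and $H$ be the second fundamental form and mean curvature with respect to a unit normal $\nu$. Parametrize the family so that it has velocity $-N\nu$ with $\fint_{\Sigma_s}N=1$, and set
\begin{equation*}
z^2=\frac12\fint_{\Sigma_s}|\mathring h|^2,\quad W=\sqrt{H^2+4},\quad k=\frac2{\sqrt3}+C_0\e,\quad Q=\frac{m^2}A(H+W)^k,
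\end{equation*}
where $C_0$ is a large universal constant. Then:
\begin{enumerate}
\item[(i)] $H'\geq(1-C\e)\left(\frac12\fint\scal+z^2+\frac34H^2\right)\geq\frac12W^2$ and $(\log A)'=-H$;
\item[(ii)] $Q$ is non-decreasing;
\item[(iii)] if $|H|\leq H_0$ on an interval of length $w$, then each $\log|\xi|$, and hence $\log m$ and $\log d$, varies by at most $3\sqrt{wH_0}+wH_0$ there;
\item[(iv)] $a|H|\leq7$.
\end{enumerate}
\end{lma}

\begin{proof}
Lemma~\ref{lma:foliation} gives $|N-1|\leq C\e$. By the variation formula for the mean curvature and the Gauss equation,
\begin{equation*}
H'=\Delta N+\left(\tfrac12\scal+\tfrac12|\mathring h|^2+\tfrac34H^2-K_{\Sigma_s}\right)N.
\end{equation*}
We divide by $N$ and integrate. Since $\int N^{-1}\Delta N\geq0$ and $\int K_{\Sigma_s}=0$, we obtain the bound for $H'$. The formula for $A$ is the first variation.

The quantity $|\xi|^2/A$ is the least Dirichlet energy of a closed $1$-form dual to $\xi$. The minimizer $\alpha$ has constant norm in the flat metric, and the derivative of the energy is $2\int N\mathring h(\alpha,\alpha)$. As $|\mathring h(\alpha,\alpha)|\leq|\mathring h||\alpha|^2/\sqrt2$, we get
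\begin{equation}\label{modulus}
\left|\left(\log\frac{|\xi|^2}A\right)'\right|\leq2(1+C\e)z.
\end{equation}
The same bound holds almost everywhere for $\log(m^2/A)$. On the other hand, (i) and $\scal\geq6$ give
\begin{equation*}
\big(\log(H+W)\big)'=\frac{H'}W\geq(1-C\e)\frac{z^2+\frac34W^2}W\geq(1-C\e)\sqrt3\,z.
\end{equation*}
This proves (ii). For (iii), note that $\int z^2\,ds\leq3H_0$ by (i), and apply \eqref{modulus} and the Cauchy-Schwarz inequality. Finally, (iv) is Lemma~\ref{lma:meridian} applied to the mean convex side of $\Sigma_s$.
\end{proof}

We say that a leaf at scale $r$ in $Y_t$ is \emph{admissible} if
\begin{equation}
r_0\leq r\leq\bar r\sqrt t,\qquad d\leq r/2,\qquad m\geq r/2.
\end{equation}
We now show that the collar around an admissible leaf improves itself.

\begin{prop}\label{prop:improve}
Given $\omega>0$, the following is true if $L$ is large depending only on $\omega$. For any admissible leaf $\Sigma$, the normal exponential map embeds $\Sigma\times[-20r,20r]$. After scaling by $r^{-2}$, the pulled back metric is $\omega$-close in $C^{[1/\omega]}$ to the product of the flat metric on $\Sigma$ with the interval.
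\end{prop}

\begin{proof}
Consider a sequence of admissible leaves with $L\to\infty$, rescaled so that $r=1$. All graphs with $|s|\leq5$ in the given collar have $a\geq L/4$, so $H\to0$ on them by Lemma~\ref{lma:ODE}(iv). Integrating Lemma~\ref{lma:ODE}(i) over this family,
\begin{equation}\label{small-energy}
\int\left(\fint_{\Sigma_s}\scal+z^2\right)ds\to0.
\end{equation}
The collar lifts to $(\mathbb R^2/\mathcal K)\times[-10,10]$ in $\tilde Y_t$. Since $\kappa\geq1/200$, lifts of points of these graphs are $1$-regular. By \eqref{small-energy} and Proposition~\ref{prop:flat}(i), the curvature and all its derivatives tend to zero on the $90$-neighborhood of $\Sigma$.

By Lemma~\ref{lma:foliation}, $z^2$ is uniformly Lipschitz in $s$. Thus \eqref{small-energy} also gives $\fint_\Sigma|h|^2\to0$. Elliptic regularity bounds all derivatives of $h$, so $h\to0$ smoothly. Consequently the Gauss curvature of $\Sigma$ and the logarithm of its conformal factor tend to zero smoothly. The pull back of $g(t)$ by the normal exponential map $E$ is therefore asymptotic to the product metric on $\Sigma\times[-50,50]$.

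It remains to prove embeddedness. Let $V$ be one side of $\Sigma$, and suppose the normal injectivity radius $\rho$ of $\Sigma$ in $V$ is at most $20$. The collar shows that $\rho\geq8$. As there are no focal points, some geodesic in $V$ of length $2\rho$ meets $\Sigma$ orthogonally at both ends. Since $h\to0$, the sheet of $E^{-1}(\Sigma)$ through its end point is a graph at height $2\rho+o(1)$ over a unit disc, and this disc covers $\Sigma$. Hence every normal geodesic into $V$ returns to $\Sigma$ after length at most $2\rho+o(1)$.

Such a geodesic has distance $\rho$ from $\Sigma$ after length $\rho$, so it returns almost orthogonally. The first return time $f$ is then smooth, and $E:\{0\leq s\leq f\}\to V$ is a local diffeomorphism taking boundary to boundary. It is thus a covering, so $\mathbb Z^2$ injects into $\pi_1(V)=\mathbb Z$. This is a contradiction.
\end{proof}

We always take $\omega<\e/2$. Then every admissible leaf is the central torus of a collar, so the foliation extends a definite distance past it on both sides. Moreover, a smooth limit of admissible leaves is a leaf.

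\begin{cor}\label{cor:extend}
Given $\omega>0$ and $\Lambda\geq2$, let $L$ be large. Suppose $\Sigma$ is a leaf in $Y_t$ at scale $r=\bar r\sqrt t\geq\Lambda r_0$ with $d\leq r/4$ and $m\geq r$. Then:
\begin{enumerate}
\item[(i)] each point within distance $10\sqrt t$ of $\Sigma$ has $r$-regular lifts, and lies on a leaf of the family through $\Sigma$ on which every $|\xi|$ is at most twice its value on $\Sigma$;
\item[(ii)] the conclusion of Proposition~\ref{prop:improve} also holds for the pull back of $g(t/\Lambda^2)$ by the same embedding.
\end{enumerate}
\end{cor}

\begin{proof}
The family through $\Sigma$ continues as long as it is admissible, and then $|H|\leq14/(Lr)$. By Lemma~\ref{lma:ODE}(iii), all $|\xi|$ change by a factor $1+O(L^{-1/2})$ for $|s|\leq20\sqrt t$. So the family stays admissible on this interval, which gives (i). By Proposition~\ref{prop:improve}, $r^2\scal$ is as small as we like on $\Sigma$. Hence (ii) follows from Proposition~\ref{prop:flat}(ii).
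\end{proof}

Next, we look for a first leaf. We call $Y$ \emph{exceptional} if on some Heegaard torus there is a non-zero integral class $\eta$ with
\begin{equation}\label{exceptional}
p\eta=n_1\mu_1+n_2\mu_2,\qquad|n_1|,|n_2|\leq10^5L^2.
\end{equation}
Assume for the rest of this section that $Y$ is not exceptional. Then the cores of $V_1$ and $V_2$ do not agree up to sign in $\Gamma$, since otherwise one of $(\mu_1\pm\mu_2)/p$ would be integral.

Given a generator $\gamma_1$ of $\Gamma$, we consider the Heegaard tori having a side $V_1$ with core $\pm\gamma_1$. We orient $\Sigma$ as $\partial V_1$ and require $\mu_1\cdot\mu_2=p$. This determines $(\mu_1,\mu_2)$ up to a common sign, so
\begin{equation}
F(\Sigma)=|\mu_1|^2+\langle\mu_1,\mu_2\rangle-|\mu_2|^2
\end{equation}
is well defined. Let $\mathcal G(g)$ be the set of those tori $\Sigma$ which are leaves at scale $m(\Sigma)/8$ for the metric $g$. By Lemma~\ref{lma:foliation}, it is a one-dimensional manifold in the smooth topology.

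\begin{lma}\label{lma:golden}
If $F(\Sigma)=0$, then $\kappa^2\geq2pA/\sqrt5$ and $d\leq m/64$.
\end{lma}

\begin{proof}
Factor $n_2^2-n_1n_2-n_1^2=l_1l_2$ into real linear forms. The condition $F=0$ says that their kernels are orthogonal, so $|n_1\mu_1+n_2\mu_2|^2=\lambda_1l_1^2+\lambda_2l_2^2$. Comparing determinants gives $5\lambda_1\lambda_2=(pA)^2$. Since $|l_1l_2|\geq1$ at non-zero integer points, $\kappa^2\geq2\sqrt{\lambda_1\lambda_2}=2pA/\sqrt5$.

Applying \eqref{lattice} to the cover $\mathbb R^2/\mathcal K$, we get $d\leq1.1pA/\kappa\leq1.3\kappa$. This settles the case $m=100\kappa$. Otherwise $a\leq100L\kappa$, and $F=0$ implies $|\mu_i|\leq2a\leq200L\kappa$. If $d>m/64$, then \eqref{lattice} shows that the shortest vector $\eta$ of $\Sigma$ has $|\eta|\leq71LA/\kappa$. Writing $p\eta=n_1\mu_1+n_2\mu_2$, we find
\begin{equation*}
|n_i|\leq\frac{|\eta|\max\{|\mu_1|,|\mu_2|\}}A\leq10^5L^2.
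\end{equation*}
So $Y$ is exceptional, contrary to our assumption.
\end{proof}

\begin{lma}\label{lma:round}
There is a neighborhood $\mathcal U$ of the round metrics on $Y$ with the following property. For $g'\in\mathcal U$ and a suitable $\gamma_1$, all zeros of $F$ in $\mathcal G(g')$ lie in one compact arc, at whose ends $F$ has opposite signs.
\end{lma}

\begin{proof}
A round metric on $Y$ has an isometric action of a $2$-torus. On its regular orbits $\mu_1\perp\mu_2$, so $F$ vanishes only at the Clifford torus and changes sign there. We take $\gamma_1$ to be the core of one side. The Clifford torus has $m/8=a/(8L)$, so it is a leaf at this scale for large $L$ by Lemma~\ref{lma:golden}. By Lemma~\ref{lma:foliation}, a short arc of leaves around it persists for nearby metrics.

Now let $g_i$ converge to the round metric and let $\Sigma_i\in\mathcal G(g_i)$ be zeros of $F$. Their scales are bounded above by the diameter of $g_i$ and below by its systole. Hence they subconverge smoothly to an embedded torus $\Sigma$ of constant mean curvature with $F=0$. If $r$ is the limit scale, then $|h|^2+|\Ric|\leq C\e r^{-2}$ on $\Sigma$, while the first non-zero eigenvalue of $\Sigma$ is at least $r^{-2}$. So every Jacobi field on $\Sigma$ with mean zero vanishes. The normal component of a Killing field is such a Jacobi field, by the divergence theorem. Thus $\Sigma$ is an orbit, and it must be the Clifford torus. By the uniqueness in Lemma~\ref{lma:foliation}, $\Sigma_i$ lies in the arc for large $i$.
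\end{proof}

We now fix the flow. Apply Lemma~\ref{lma:terminal} to this $\mathcal U$. We may decrease $r_0$ freely, and we then choose $\delta$ so small that Lemma~\ref{lma:Perelman} holds and no surgery affects a point with $|\Rm|\leq Cr_0^{-2}$.

\begin{prop}\label{prop:start}
There are $t\in(0,T]$ and a leaf in $Y_t$ at scale $r=\bar r\sqrt t$ with
\begin{equation}
m=8r,\qquad d\leq r/8,\qquad m^2/A\geq p/(2L^2).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal G$ be the set of pairs $(\Sigma,t)$ with $t\in(0,T]$ and $\Sigma\in\mathcal G(g(t))$. Write $r=m(\Sigma)/8$ and
\begin{equation*}
Z=\{(\Sigma,t)\in\mathcal G:\ F(\Sigma)=0,\ r\leq\bar r\sqrt t\}.
\end{equation*}
By Lemma~\ref{lma:golden}, it suffices to find a point of $Z$ with $r=\bar r\sqrt t$.

\medskip
\noindent{\bf Claim.} The set $Z$ is compact. Near each of its points, $\mathcal G$ is a surface with coordinates $(s,t)$ given by Lemma~\ref{lma:foliation}.

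\begin{proof}[Proof of Claim]
Let $(\Sigma,t)\in Z$. Since $d\leq r/8$, loops on $\Sigma$ of length at most $r$ generate $\Gamma$. So $r\geq r_0$ by Lemma~\ref{lma:terminal}(ii), and $\Sigma$ is admissible. In particular $t\geq(r_0/\bar r)^2$, and the collars lie in a compact part of the space-time which no surgery affects. The balls exchanged in a surgery lie inside $V_1$ or $V_2$, so a surgery changes neither the meridians nor the classes of the cores. This gives the coordinates $(s,t)$, also across surgery times.

The tori in $Z$ have bounded area and bounded derivatives of $h$, and they have the embedded neighborhoods of Proposition~\ref{prop:improve}. Hence every sequence in $Z$ subconverges smoothly, and the limit is a leaf which again belongs to $Z$.
\end{proof}

Suppose that $r<\bar r\sqrt t$ on all of $Z$. Then $Z$ is open in the zero set of $F$. For each $t$, choose a compact one-dimensional submanifold $J\subset\mathcal G(g(t))$ on which $r<\bar r\sqrt t$, and whose interior contains the time $t$ slice of $Z$. Let $\deg(t)$ be the number of points of $\partial J$ at which $F>0$, counted mod $2$. It does not depend on $J$.

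By the Claim, we can transport $J$ to nearby times so that it still contains the slices of $Z$, with the same signs on $\partial J$. So $\deg$ is constant on $(0,T]$. It is $0$ for $t<(r_0/\bar r)^2$, where $Z$ is empty. At time $T$, every collar has scale less than $\bar r\sqrt T$ by Lemma~\ref{lma:terminal}(i), so $\deg(T)=1$ by Lemma~\ref{lma:round}. This contradiction completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{main}, Proposition~\ref{example} and Corollary~\ref{rate}}

With the first leaf in hand, we can prove the upper bound.

\begin{proof}[Proof of Theorem~\ref{main}]
By Jordan's theorem, $\Gamma$ has an abelian subgroup of universally bounded index. This subgroup acts freely on $\mathbb S^3$, so it is cyclic. The systole does not decrease under coverings, and $\sys(g)\leq\pi$ by \cite{BBEN,CW}. We may therefore assume that $Y$ is a lens space, that $\beta>0$, and that $p=|\Gamma|$ is large depending on $\beta$.

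Choose $\e$ so small that Section 3 applies and $\beta k<1-3\e$. Let $c_1\in(0,1)$ be the universal constant in \eqref{loss} below, and choose $\Lambda\geq8$ with $\Lambda^{-\e}\leq c_1$. Then choose $L$ large depending on $\e$ and $\Lambda$. These constants depend only on $\beta$.

Suppose first that $Y$ is exceptional. By Ketover, Liokumovich and Song \cite{KLS}, every Heegaard torus in a lens space with $p\geq3$ and positive scalar curvature is isotopic to a minimal torus. Thus \eqref{exceptional} holds on a minimal Heegaard torus. By Lemma~\ref{lma:meridian}, its two meridians have representatives of length at most $6$. These intersect, so $p\eta$ is represented by a loop of length at most $CL^2$. On any Riemannian $2$-torus, the least length in the class $p\eta$ is $p$ times the least length in the class $\eta$, see \cite{Hedlund}. For $p>10^5L^2$ we have $\eta\notin\mathcal K$, and hence $\sys(g)\leq CL^2/p$.

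From now on $Y$ is not exceptional. We fix the flow as in Section 3, with $r_0\leq\bar r/(10\Lambda p)$. We construct leaves $\Sigma^j$ in $Y_{t_j}$ at scales $\rho_j=\bar r\sqrt{t_j}\leq\Lambda^{-j}$ which satisfy
\begin{equation}\label{induction}
H\geq0,\qquad d\leq\frac{\rho_j}4,\qquad4\rho_j\leq m\leq2\Lambda\rho_j,\qquad Q\geq\frac{c_1^j\,p}{2L^2}.
\end{equation}
Proposition~\ref{prop:start} provides $\Sigma^0$, where we choose $\nu$ so that $H\geq0$. Given $\Sigma^j$, we will either finish the proof or construct $\Sigma^{j+1}$. Write $t=t_j$ and $r=\rho_j$.

Since $\Sigma^j$ carries $\Gamma$, we have $\sys(Y_t,g(t))\leq r$. If $r\leq p^{-\beta}$, we are done by \eqref{sys-monotone}. So we assume $r>p^{-\beta}$. Then $\Lambda^j\leq p$, and hence $c_1^j\geq p^{-\e}$. Lemma~\ref{lma:ODE}(iv) gives $H+W\leq C/r$ on $\Sigma^j$, so \eqref{induction} yields
\begin{equation}\label{area}
A(\Sigma^j)\leq C(\beta)\,p^{-1+\e}r^{2-k}.
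\end{equation}

We follow the foliation $\Sigma_s$ from $\Sigma_0=\Sigma^j$ in the direction $-\nu$. Along it, $H$ increases and $A$ decreases. It continues as long as it is admissible, but it cannot continue forever because $H'\geq W^2/2$. Hence there is a first $s_*\geq0$ at which either $d\geq r/(8\Lambda)$ or $m=r$.

\medskip
\noindent{\bf Case 1:} $d\geq r/(8\Lambda)$ at $s_*$. By \eqref{lattice} and \eqref{area}, the shortest vector $\eta$ of $\Sigma_{s_*}$ satisfies
\begin{equation*}
|\eta|\leq C(\beta)\,p^{-1+\e}r^{1-k}\leq C(\beta)\,p^{-1+\e+\beta(k-1)}\leq C(\beta)\,p^{-\beta-2\e}.
\end{equation*}
As $\kappa\geq r/100>p^{-\beta}/100$ and $p$ is large, $\eta$ defines a non-trivial element $\gamma\in\Gamma$. Let $x$ be a lift of a point of $\Sigma_{s_*}$. By Corollary~\ref{cor:extend}(i), all points of $B_t(x,10\sqrt t)$ are $r$-regular, and $\gamma$ moves them by at most $\ell=p^{-\beta-\e}$. By Proposition~\ref{prop:improve}, $t\cdot\scal(x,t)\leq\omega_2$. Proposition~\ref{prop:transfer} now gives
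\begin{equation*}
\sys(g)\leq Cp^{-(\beta+\e)(1-\e)}\leq Cp^{-\beta}.
\end{equation*}

\medskip
\noindent{\bf Case 2:} $d<r/(8\Lambda)$ on $[0,s_*]$ and $m=r$ at $s_*$. Let $s_1<s_2<s_3=s_*$ be the first parameters at which $m$ equals $4r$, $2r$ and $r$. Put $w_1=s_2-s_1$ and $w_2=s_3-s_2$. Lemma~\ref{lma:ODE}(iii) shows that $w_1H(s_2)\geq c$. Integrating $H'\geq W^2/2$, we then obtain
\begin{equation}\label{widths}
w_2\leq\frac2{H(s_2)}\leq Cw_1,\qquad w_2\leq\frac C{W(s_1)}.
\end{equation}

Set $t_{j+1}=t/\Lambda^2$, and let $x(s)$ be an orthogonal trajectory of the foliation. We write $o(1)$ for quantities which tend to zero as $L\to\infty$ with $\e$ and $\Lambda$ fixed. By Corollary~\ref{cor:extend}(ii), each $\Sigma_s$ is the central torus of a collar for $g(t_{j+1})$ at scale $r/\Lambda$, whose metric is $o(1)$-close to the product. Let $\hat\Sigma_s$ be the leaf of this collar through $x(s)$. Its values $\hat A,\hat m,\hat d$ agree with $A,m,d$ up to factors $1+o(1)$. By the uniqueness in Lemma~\ref{lma:foliation}, these leaves form a smooth family. Since $x'(s)$ is almost a unit normal, the parameter $\sigma$ of Lemma~\ref{lma:ODE} for this family satisfies $1/2\leq d\sigma/ds\leq2$.

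The closeness of the two metrics does not let us compare $\hat H$ with $H$ directly, because $rH$ may be arbitrarily small. We use the change of shape instead. Since $A$ decreases,
\begin{equation*}
\int_{s_1}^{s_2}\hat H\,d\sigma=\log\frac{\hat A(s_1)}{\hat A(s_2)}\geq-o(1).
\end{equation*}
As $\hat H$ is increasing, this and \eqref{widths} give $\hat H\geq-o(1)/w_2$ on $[s_2,s_3]$. On that interval $\hat m$ drops by a factor $2-o(1)$, so $\max|\hat H|\geq c/w_2$ by Lemma~\ref{lma:ODE}(iii). It follows that
\begin{equation*}
\hat H(s_3)\geq\frac c{w_2}\geq c\,W(s_1).
\end{equation*}
Moreover, $m^2/A$ at $s_3$ is at least $1/16$ of its value at $s_1$. Together with Lemma~\ref{lma:ODE}(ii), this gives
\begin{equation}\label{loss}
Q(\hat\Sigma_{s_3})\geq c_1Q(\Sigma_{s_1})\geq c_1Q(\Sigma^j),
\end{equation}
where $c_1$ is independent of $\e$, $\Lambda$ and $L$. Thus $\Sigma^{j+1}=\hat\Sigma_{s_3}$ satisfies \eqref{induction}.

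Since $\rho_j\leq\Lambda^{-j}$, Case 2 occurs only finitely many times, and the theorem follows.
\end{proof}

The examples are modeled on the equality case of Lemma~\ref{lma:ODE}(ii), which is a metric of Kasner type. The use of a quadratic irrational to keep all loops long is familiar from systolic geometry, see Pittet \cite{Pittet}.

\begin{proof}[Proof of Proposition~\ref{example}]
Let $k_0=2/\sqrt3$ and $\phi=(1+\sqrt5)/2$. Let $\mathcal L\subset\mathbb R^2$ be the image of $\mathbb Z[\phi]$ under its two real embeddings. This lattice has covolume $\sqrt5$, and $|uv|\geq1$ for all non-zero $(u,v)\in\mathcal L$. For a large integer $n$, define $\theta$ by $\cot^{k_0}(\theta/2)=\phi^{2n}$. On $[\theta,\pi-\theta]\times\mathbb R^2/\mathcal L$, consider
\begin{equation*}
ds^2+f\left(b\,du^2+b^{-1}dv^2\right),\qquad f=\theta^{4/3}\sin^{2/3}s,\quad b=\left(\frac{\tan(s/2)}{\tan(\theta/2)}\right)^{k_0}.
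\end{equation*}
The slices have $H=\frac23\cot s$ and $z=1/(\sqrt3\sin s)$, so
\begin{equation*}
\scal=-2H'-\tfrac32H^2-2z^2=\tfrac23.
\end{equation*}
Every non-contractible loop in a slice has length at least $\sqrt{2f}\geq\theta$.

Multiplication by the unit $\phi^{-2n}$ is an isometry between the two boundary tori. It takes $\mu_1=(1,1)$ to $\mu_2=(\phi^{-2n},\phi^{2n})$, and these have length $\ell=\sqrt{2f(\theta)}\in[\theta,2\theta]$. Let $D$ be a disc of angular radius $\pi/3$ in a round sphere, scaled to have perimeter $\ell$. We fill each boundary torus with the quotient of $D\times\mathbb R$ by a screw motion, so that the boundary metrics match and the meridians are $\mu_1$ and $\mu_2$. The result is a lens space with
\begin{equation*}
p=\frac{\phi^{2n}-\phi^{-2n}}{\sqrt5}\geq c\,\theta^{-k_0}.
\end{equation*}

The cores of the fillings have length $\sqrt5f(\theta)/\ell\geq\theta$, and the slice metrics change by a bounded factor over distance $\theta$. A loop of length at most $c\theta$ therefore lies in a region with a $C$-Lipschitz deformation retraction onto a slice or a core. So it is contractible if $c$ is small.

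The fillings have $\scal\geq1$, and their boundaries have mean curvature $\pi/\ell>\frac23\cot\theta$. Under this inequality, the metric can be smoothed along the two tori with arbitrarily small loss in the scalar curvature lower bound and arbitrarily small change in $C^0$, see \cite{BMN,HL}. After scaling by a fixed factor, $\scal\geq6$ and $\sys\geq c\theta\geq c\,p^{-\sqrt3/2}$.
\end{proof}

The rate of decay is now immediate.

\begin{proof}[Proof of Corollary~\ref{rate}]
The product defining $\mathcal S(Y)$ is scale invariant. Theorem~\ref{main} gives $\mathcal S(Y)\leq6C(\beta)^2|\Gamma|^{-2\beta}$ for every $\beta<\sqrt3/2$. Proposition~\ref{example} gives lens spaces with $\mathcal S(Y)\geq c\,p^{-\sqrt3}$ and $p\to\infty$.
\end{proof}

\end{document}
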